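\documentclass[10pt]{llncs}
\usepackage{amsmath,amssymb,fullpage,enumerate,algorithm,algpseudocode}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\reals}{\mathbb{R}}
\DeclareMathOperator{\EE}{\mathbb{E}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\nnz}[1]{\mathrm{nnz}(#1)}
\newcommand{\sgn}{\mathrm{sgn}}
\newtheorem{fact}[theorem]{Fact}

\title{A Deterministic Power Method and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we give a deterministic substitute for the random starting vector of the power method. Its core is a hyperbolic cosine algorithm that balances a sparse matrix in close to linear time by monitoring a small family of closed walks. We apply it to two problems for which the known fast algorithms are randomized. Fix any $\delta>0$. First, for all small $\eps$, we decode Ta-Shma's explicit binary codes of length $N$, distance $(1-\eps)/2$ and rate $\eps^{2+o(1)}$ in deterministic $\OO_\eps(N^{1+\delta})$ time. Second, we approximate the maximum cut of a graph with $m$ edges within a constant factor larger than $1/2$ in deterministic $\OO(m^{1+\delta})$ time. If some cut contains a $1-\eps$ fraction of the edges, the cut we find contains a $1-\OO(\sqrt{\eps})-o(1)$ fraction.
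\end{abstract}

\section{Introduction}
The power method approximates the top eigenvector of a sparse matrix in nearly linear time, provided that it starts from a random vector. Any $n-1$ starting vectors fixed in advance may all be orthogonal to that eigenvector. The usual deterministic remedy is to start once from every coordinate vector, at a cost of $\widetilde{\OO}(mn)$ for a matrix of size $n$ with $m$ non-zero entries. Better methods are known for dense matrices with bounded entries, where quadratic time is acceptable~\cite{DKMRS,FLZ,BDMRSW}; the recent algorithm of~\cite{WR26} still iterates from every coordinate vector. For sparse graphs, there are deterministic almost-linear time algorithms for cut problems~\cite{CGLNPS,Chuzhoy}. They lose polylogarithmic factors, so they cannot tell one constant eigenvalue from another.

Zouzias~\cite{Zouzias} extended Spencer's hyperbolic cosine algorithm~\cite{Spencer} to matrices; see also~\cite{WX}. He observed that the greedy step becomes fast when the potential has a cheap description. For Cayley graphs, the potential is a count of closed walks, and the group structure makes this count easy. Li and Vaughn~\cite{LV} recently used a potential of this kind to sparsify graphs in $m^{1+o(1)}+\widetilde{\OO}_\eps(n^2)$ time. Here we take the closed-walk idea to matrices with no symmetry. We build a family of only about $m^{1+\delta}$ closed walks that controls the operator norm, and we run the hyperbolic cosine algorithm on that family. This lets us shrink a matrix repeatedly without losing its large eigenvalues. We apply the resulting method to decoding and to the maximum cut problem.

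Ta-Shma~\cite{TaShma} constructed explicit binary codes of distance $(1-\eps)/2$ and rate $\eps^{2+o(1)}$, close to the Gilbert--Varshamov bound. They were first decoded using the sum-of-squares hierarchy~\cite{JQST}, which also gives list decoding up to the Johnson bound~\cite{RR}. These algorithms take polynomial time with a large exponent. Jeronimo, Srivastava and Tulsiani~\cite{JST} obtained nearly linear time through a weak regularity lemma; see also~\cite{BD}. Their decoder is randomized, because it relies on a fast solver for a cut norm relaxation~\cite{AN,AK}. Deterministic almost-linear time decoding near the Gilbert--Varshamov bound is known for codes that are sampled at random~\cite{KRRSS}. To our knowledge, no explicit binary code of rate $\eps^{2+o(1)}$ was known to have a deterministic subquadratic decoder. We show that Ta-Shma's codes have one with exponent arbitrarily close to $1$.

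Our second problem is maximum cut. A greedy pass achieves the ratio $1/2$ in linear time. The Goemans--Williamson algorithm~\cite{GW} can be derandomized in polynomial time~\cite{MR,EIO}. Its nearly linear time version~\cite{AK} and Trevisan's spectral algorithm~\cite{Trevisan} both use random vectors. We are not aware of an earlier deterministic algorithm that beats $1/2$ by a constant on all sparse graphs in subquadratic time.

\paragraph{Organization of the Paper.}
The balancing algorithm is in \S~\ref{sec:balance}, and the deterministic power method is in \S~\ref{sec:power}. We treat decoding in \S~\ref{sec:codes} and maximum cut in \S~\ref{sec:maxcut}. Proofs that are not given in these sections appear in the Appendix.

\subsection*{Our Results}
Call a matrix \emph{normalized} if it is real symmetric and the absolute values in each row sum to at most one. The following theorem underlies both applications.

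\begin{theorem}\label{thm:power}
For every $\delta>0$ there are constants $C\ge1$ and $0<c\le\delta$ such that the following holds for all large $n$. Let $A$ be a normalized matrix of size $n$, let $n^{-c}\le\lambda\le1-n^{-c}$, and let $0<\mu\le1$. A deterministic algorithm, running in $\OO((n+\nnz{A})n^{\delta})$ time, returns one of the following:
\begin{enumerate}[(a)]
\item a vector $x\in[-1,1]^n$ with $\norm{x}^2\ge\mu n^{1-\delta}$ and $\norm{Ax}\ge\lambda^C\norm{x}$;
\item a set $Y\subseteq[n]$ with $|Y|\le\mu n$ such that $\norm{Ax}\le\lambda\norm{x}$ for every $x$ that vanishes on $Y$.
\end{enumerate}
\end{theorem}

For $\mu<1/n$, outcome (b) certifies $\norm{A}\le\lambda$. For larger $\mu$, the vector in (a) is spread over many coordinates, so algorithms that call the theorem repeatedly need few calls. Our main application is to decoding.

\begin{theorem}\label{thm:codes}
For every $\delta>0$ there is $c>0$ such that the following holds for all sufficiently small $\eps$. Ta-Shma's explicit binary codes of length $N$, relative distance at least $(1-\eps)/2$ and rate $\eps^{2+o(1)}$ can be list decoded from a
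\[ \tfrac12-2^{-c\,(\log(1/\eps))^{1/6}} \]
fraction of errors in deterministic $\OO_\eps(N^{1+\delta})$ time. In particular, they can be decoded up to half their distance within this time.
\end{theorem}

The radius agrees with that of the randomized decoder of~\cite{JST}, up to the constant $c$. As there, the description of the code is available to the decoder.

\begin{theorem}\label{thm:maxcut}
For every $\delta>0$ there are $C,c>0$ and a deterministic $\OO(m^{1+\delta})$ time algorithm with the following guarantee. Given a graph with $m$ positively weighted edges in which some cut has a $1-\eps$ fraction of the weight, it finds a cut with at least a $1-C\sqrt{\eps+m^{-c}}$ fraction. Moreover, it approximates the maximum cut of every graph within a factor of $1/2+c$.
\end{theorem}

The square root is optimal under the Unique Games Conjecture~\cite{KKMO}. We do not match the randomized algorithms in every respect. Our overhead is $n^\delta$ rather than polylogarithmic, our constants deteriorate very quickly as $\delta\to0$, and we do not reach the Goemans--Williamson ratio.

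\paragraph{Preliminaries.}
We write $\norm{\cdot}$ for the Euclidean and operator norms, $\nnz{A}$ for the number of non-zero entries, and $A[S,T]$ for a submatrix. We set $\sgn(0)=1$ and $\norm{A}_{\infty\to1}=\max\{\ip{z'}{Az}: z,z'\in[-1,1]^n\}$. A normalized matrix has operator norm at most one and maps $[-1,1]^n$ into itself. Instances of bounded size are solved by exhaustive search. Running times count arithmetic operations and evaluations of $\exp$, on numbers of polynomially bounded magnitude.

If $A$ is symmetric, then $\norm{A^ix}^2\le\norm{A^{i-1}x}\norm{A^{i+1}x}$ by Cauchy--Schwarz. Hence, whenever $A^tx\neq0$,
\begin{equation}\label{eq:ratio}
\frac{\norm{Ax}}{\norm{x}}\ \le\ \left(\frac{\norm{A^tx}}{\norm{x}}\right)^{1/t}\ \le\ \frac{\norm{A^{t}x}}{\norm{A^{t-1}x}} .
\end{equation}
The left inequality also holds when $A^tx=0$, since then $Ax=0$. We use two standard sample spaces, both of which can be listed in time nearly linear in their total length.

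\begin{fact}[\cite{AGHP,ABI}]\label{fact:spaces}
There is an explicit multiset of $\OO((\log(2p)/\xi)^2)$ vectors $s\in\{\pm1\}^p$ with $|\EE s_us_v|\le\xi$ for all $u\ne v$. There is also an explicit multiset of $\OO(p^2)$ vectors in $\{\pm1\}^p$ whose coordinates are uniform and $4$-wise independent.
\end{fact}

\section{Balancing Sparse Matrices: a hyperbolic cosine algorithm on closed walks}\label{sec:balance}
We begin with Spencer's algorithm, in a form that accounts for variances.

\begin{lemma}[\cite{Spencer}]\label{lem:spencer}
Vectors $a_1,a_2,\ldots\in\reals^p$ arrive one at a time, and each may depend on the signs chosen before it. Suppose that $\sum_i a_i(u)^2\le\sigma^2$ for every $u$, where $\sigma$ is known. Then signs $s_i$ can be chosen on arrival so that $|\sum_i s_ia_i(u)|\le\sigma\sqrt{2\ln(2p)}$ for every $u$. The time is $\OO(p+\sum_i(1+\nnz{a_i}))$.
\end{lemma}

In this section and the next, $\gamma\le1/100$ is a fixed reciprocal of an integer and $n$ is sufficiently large in terms of $\gamma$. Hidden constants may depend on $\gamma$. All matrices are indexed by a set $X$ with $|X|\le n$.

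Let $E$ be a set of unordered pairs from $X$, with loops allowed, such that every index lies in at most $d$ pairs. Let $\sigma\in\{\pm1\}^E$. For $s\in\{\pm1\}^E$, let $M(s)$ be the symmetric matrix with $\sigma_es_e$ at the positions of $e\in E$ and zeros elsewhere. We want signs for which $\norm{M(s)}$ is polynomially smaller than $d$. The potentials of~\cite{Zouzias,BL} find such signs by accounting for all closed walks, and there are too many of those.

We square the matrix repeatedly instead. Each time, we join two walks only if their free ends have nearby indices. After a constant number of squarings, every surviving walk is closed. Sparse squaring is familiar from~\cite{RV}, and norm certificates built from short walks appear in~\cite{OS}. In our version the walks are fixed before any sign is chosen.

A \emph{term} $(u,v,\sigma,I)$, with $\sigma=\pm1$ and $I\subseteq E$, stands for the monomial $\sigma\prod_{e\in I}s_e$ placed in row $u$ and column $v$. A list of terms represents the sum of these single-entry matrices. Set
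\[ k=2/\gamma,\qquad r=\lceil n^{\gamma/2}\rceil,\qquad h=\lfloor n^{\gamma2^{-k-2}}\rfloor,\qquad D_i=h^{2^i},\qquad \Delta_i=d\,h^{2^i-1}, \]
and write the indices in $X$ with $k$ digits in base $r$.

\begin{algorithm}
\caption{Closed-Walk Hyperbolic Cosine}\label{alg:balance}
\begin{algorithmic}[1]
\Procedure{Balance}{$E,\sigma,d$}
\State Let $\mathcal T_0$ list one term $(u,v,\sigma_e,\{e\})$ for each position $(u,v)$ of each $e\in E$
\For{$i=0$ to $k-1$}
\State In each column of $\mathcal T_i$, group the terms by the first $i+1$ digits of their row
\State Cut each group into bundles of $D_i$ terms, the last one possibly smaller
\State For each ordered pair $(u,v,\sigma,I),(u',v,\sigma',I')$ in a bundle with $I\cap I'=\emptyset$, put $(u,u',\sigma\sigma',I\cup I')$ in $\mathcal T_{i+1}$
\EndFor
\For{$e\in E$, in a fixed order}
\State Let $a_e(u)$ be the sum of $\sigma\prod_{f\in I\setminus\{e\}}s_f$ over the terms $(u,u,\sigma,I)\in\mathcal T_k$ in which $e$ is the last element of $I$
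\State Choose $s_e$ by Lemma~\ref{lem:spencer} for the vector $(a_e/\Delta_k,\ \mathbf 1_e/d)\in\reals^{X}\times\reals^X$
\EndFor
\State \textbf{Output:} $s$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:balance}
There is $\kappa_0=\kappa_0(\gamma)>0$ such that, if $d\ge n^\gamma$, Algorithm~\ref{alg:balance} runs in $\OO((|X|+|E|)n^\gamma)$ time and outputs signs with
\[ \norm{M(s)}\le n^{-\kappa_0}d\qquad\text{and}\qquad \Big|\sum_{e\ni u}s_e\Big|\le n^{-\kappa_0}d\quad\text{for all }u\in X. \]
\end{theorem}

Rounding a matrix one binary digit at a time, as in~\cite{LSV}, gives the two subroutines that we need.

\begin{lemma}\label{lem:round}
There are $0<\kappa\le\gamma^2$ and a scalar $\omega=\omega(n,\gamma)\in(0,1]$ for which the following hold with $\eta=n^{-\kappa}$.
\begin{enumerate}[(a)]
\item For normalized $A$, a procedure $\textsc{Round}(A)$ computes in $\widetilde\OO((|X|+\nnz{A})n^\gamma)$ time a normalized matrix $\widetilde A$ with at most $4n^\gamma$ non-zero entries per row. It satisfies $\|\widetilde A-A\|\le\eta$, and all entries of $\widetilde A-\omega A$ are at most $n^{-\gamma}$ in absolute value.
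\item Let $A$ be normalized with at most $4n^\gamma$ non-zero entries per row, and let $\ell$ be a power of two. A procedure $\textsc{Power}(A,\ell)$ computes in $\widetilde\OO(|X|n^{3\gamma}\log 2\ell)$ time a normalized matrix $P$ with the same sparsity bound. It satisfies $\norm{P-A^\ell}\le\ell\eta$, and all entries of $P-\omega^{\ell-1}A^\ell$ are at most $\ell n^{-\gamma}$ in absolute value.
\end{enumerate}
\end{lemma}

\section{A Deterministic Power Method}\label{sec:power}
The method rests on a dichotomy for a power $P\approx A^\ell$. If many rows of $P$ contain a large entry, then combining the corresponding coordinate vectors gives a good starting vector. This is similar to the use of return probabilities in~\cite{ABS}. Otherwise the rows of $P$ are spread out. We can then split the indices into $K$ parts so that no row gives any part much more than its share. The columns of $P$ in one part, scaled by about $\sqrt K$, form a contraction $B_j$, and we recurse on $B_j^\top A^2B_j$.

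Recursion on $K$ equal parts also appears in~\cite{CGLNPS}, where each level loses a polylogarithmic factor in the expansion. Here, passing a vector up one level loses only a factor of two in its stretch.

Assume that $n$ is a power of two. Let $K$ be the power of two in $[n^{\gamma/10},2n^{\gamma/10})$, let $\zeta=K^{-3}$, and let $\ell$ be the least power of two that is at least $2\gamma/\kappa$.

\begin{algorithm}
\caption{Search for a Stretched Vector}\label{alg:search}
\begin{algorithmic}[1]
\Procedure{Search}{$A,\mu$}\Comment{$A$ is indexed by $X$}
\State Set $P=\textsc{Power}(A,\ell)$ and $Y=\{u\in X: |P_{uv}|>\zeta\text{ for some }v\}$
\If{$|Y|>\mu|X|$}
\State List the sign vectors on $Y$ given by Fact~\ref{fact:spaces} with $\xi=\zeta^2/8$, extended by zero
\State \Return the vector $A^{\ell-1}x$, where $x$ maximizes $\norm{A^\ell x}$ over this list\label{step:local}
\EndIf
\State \textbf{if} $|X|\le K$ \textbf{then} \Return the set $Y$\label{step:base}
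\State Let $P'$ be $P$ with its entries of absolute value above $\zeta$ set to zero
\State Split $X$ into equal parts $X_1,\ldots,X_K$ with $\sum_{u\in X_j}|P'_{vu}|\le2/K$ for all $v,j$\label{step:split}
\For{$j=1$ to $K$}
\State Set $B_j=\sqrt{K/2}\,P'[X,X_j]$ and $A_j=\textsc{Round}(B_j^\top A^2B_j)$
\State \textbf{if} \Call{Search}{$A_j,\mu$} returns a vector $x$ \textbf{then} \Return the vector $\sqrt{K/2}\,B_jx$\label{step:lift}
\State Otherwise, let $Y_j$ be the set that it returns
\EndFor
\State \Return the set $Y\cup Y_1\cup\cdots\cup Y_K$\label{step:union}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:search}
There is $0<\kappa'\le\kappa/2$, depending only on $\gamma$, such that the following holds. Let $A$ be normalized, of size $n$, with at most $4n^\gamma$ non-zero entries per row. Algorithm~\ref{alg:search} runs in $\OO(n^{1+6\gamma})$ time and returns one of the following:
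\begin{enumerate}[(a)]
\item $x\in[-1,1]^n$ with $\norm{x}^2\ge\mu n^{1-12\gamma}$ and $\norm{Ax}\ge n^{-2\kappa/3}\norm{x}$;
\item $Y$ with $|Y|\le(1+10/\gamma)\mu n$ such that $\norm{Ax}\le n^{-\kappa'}\norm{x}$ whenever $x$ vanishes on $Y$.
\end{enumerate}
\end{lemma}

Theorem~\ref{thm:power} follows by applying this lemma to a suitable power of the input. Collecting many vectors from Theorem~\ref{thm:power} and rounding them with $4$-wise independent signs, as in~\cite{AN}, gives a cut norm algorithm.

\begin{theorem}\label{thm:cutnorm}
For every $\delta>0$ there is $C_1\ge1$ such that the following holds for every fixed $0<\eps\le1/2$. Given a normalized matrix $A$ of size $n$, a deterministic $\OO_\eps((n+\nnz{A})n^\delta)$ time algorithm either correctly reports that $\norm{A}_{\infty\to1}<\eps n$, or finds $z,z'\in\{\pm1\}^n$ with $\ip{z'}{Az}\ge\eps^{C_1}n$.
\end{theorem}

We leave open whether the exponent $C$ in Theorem~\ref{thm:power} can be brought arbitrarily close to one within the same running time.

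\section{Decoding Ta-Shma's Codes}\label{sec:codes}
Let $W\subseteq[n]^k$ with $k\ge2$, and let $w=(w_1,\ldots,w_k)$ be uniform in $W$. Write $w_{<t}$ and $w_{\le t}$ for its prefixes. In this section, $\norm{\cdot}_1$ and $\norm{\cdot}_2$ are taken with respect to this probability measure. We call $W$ \emph{$\tau$-splittable} if every $w_t$ is uniform on $[n]$ and
\begin{equation}\label{eq:split}
\norm{\EE[x(w_t)\mid w_{<t}]-\EE x}_2\le\tau\norm{x}_2\qquad\text{for all }x\in\reals^n\text{ and }2\le t\le k .
\end{equation}
This is implied by the notion of a regular $\tau$-splittable collection in~\cite{JST}, which asks for more splits. We write bits as signs. The \emph{direct sum} of $z\in\{\pm1\}^n$ is the word $\chi_z(w)=\prod_tz(w_t)$, indexed by $W$. We use the following description of Ta-Shma's codes. The base code in it is a code of Guruswami and Indyk~\cite{GI}, with every symbol repeated a constant number of times.

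\begin{fact}[\cite{TaShma}, in the form given in~\cite{JST}]\label{fact:tashma}
For every sufficiently small $\eps$ there are $k$ and $\tau$ with
\[ \Omega(\log^{1/3}(1/\eps))\le k\le\OO(\log(1/\eps)),\qquad \tau\le\exp(-\Omega(\log^{1/6}(1/\eps))), \]
such that for infinitely many $n$ there are an explicit $\tau$-splittable $W\subseteq[n]^k$ of size $N=\OO_\eps(n)$ and an explicit binary linear code $\mathcal C_0$ of length $n$ with the following properties. The code $\mathcal C_0$ can be encoded, and decoded from $n/10$ errors, in deterministic $\widetilde\OO_\eps(n)$ time. The code $\{\chi_z:z\in\mathcal C_0\}$ has rate $\eps^{2+o(1)}$, and any two of its words differ in a fraction of positions between $(1-\eps)/2$ and $(1+\eps)/2$.
\end{fact}

For a function $g$ of $w_{\le t}$ and $x\in\reals^n$, define a function of $w_{<t}$ by
\[ B_gx=\EE[\,g(w_{\le t})\,x(w_t)\mid w_{<t}\,]. \]
The next lemma is a weak regularity lemma in the spirit of~\cite{FK,JST}. The algorithm of~\cite{JST} uses a constant-factor approximation of the cut norm. Theorem~\ref{thm:cutnorm} loses a power and needs bounded rows, so we use a different potential.

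\begin{lemma}\label{lem:regularity}
Fix $\delta>0$ and $0<\alpha\le1/2$, and set $\nu=\alpha^{4C_1}$. Let $W$ be $\tau$-splittable with $\tau\le\alpha\nu$ and $|W|=\OO(n)$. Let $g$ be a $[-1,1]$-valued function of $w_{\le t}$, where $t\ge2$. In deterministic $\OO(n^{1+\delta})$ time we can compute a partition $\mathcal P$ of $[n]$ into at most $2^{1/\nu^2}$ parts such that
\[ \norm{B_g(x-\bar x)}_1\le6\alpha\qquad\text{for all }x\in[-1,1]^n , \]
where $\bar x$ replaces $x$ by its average on each part. The hidden constant depends on $\delta,\alpha,k$ and $|W|/n$.
\end{lemma}

The decoder removes one coordinate of the tuples at a time. It is started with $t=k$ and with $g$ equal to the received word.

\begin{algorithm}
\caption{Candidate Generation for Direct Sum Codes}\label{alg:decode}
\begin{algorithmic}[1]
\Procedure{Peel}{$g,t$}
\State \textbf{if} $t=1$ \textbf{then} \Return
\State Compute the partition $\mathcal P$ of Lemma~\ref{lem:regularity} for $g$
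\For{every $y:[n]\to\alpha\mathbb Z\cap[-1,1]$ that is constant on the parts of $\mathcal P$}
\State Add $\sgn(y)$ to the list of candidates, and call \Call{Peel}{$B_gy,t-1$}
\EndFor
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:peel}
For every $\delta>0$ there is $C_2$ such that the following holds. Let $0<\beta\le1$ satisfy $\beta^2\ge8\cdot0.9^{k-1}$, and let $W\subseteq[n]^k$ be $\tau$-splittable with $\tau\le(\beta/k)^{C_2}$ and $|W|=\OO(n)$. Given $g\in\{\pm1\}^W$, Algorithm~\ref{alg:decode} with $\alpha=\beta/(14k)$ produces $\OO(1)$ candidates in $\OO(n^{1+\delta})$ time. Every $z\in\{\pm1\}^n$ with $\EE[g\chi_z]\ge\beta$ differs from some candidate in at most $n/10$ positions. The hidden constants depend on $\delta,\beta,k$ and $|W|/n$.
\end{theorem}

\begin{proof}
Since $\beta/k\le1/2$, a large enough $C_2$ gives $\tau\le\alpha\nu$ and $\tau<\beta^2/80$. The recursion has depth $k-1$ and constant branching, and all its functions take values in $[-1,1]$. This gives the bounds on the time and on the list.

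Fix $z$ and set $g_k=g$. At level $t$, follow a branch $y_t$ that is within $\alpha$ of $\bar z$ in every coordinate, and put $g_{t-1}=B_{g_t}y_t$. By Lemma~\ref{lem:regularity}, $\norm{B_{g_t}z-g_{t-1}}_1\le7\alpha$. So the correlation $\EE[g_t\prod_{i\le t}z(w_i)]$ drops by at most $7\alpha$ per level, and
\[ \norm{g_1}_2\ \ge\ \EE[g_1z(w_1)]\ \ge\ \beta-7k\alpha\ =\ \beta/2 . \]
On the other hand, Cauchy--Schwarz and \eqref{eq:split} applied to $y_t^2$ give
\[ \norm{g_{t-1}}_2^2\ \le\ \EE\big[\EE[g_t^2\mid w_{<t}]\cdot\EE[y_t(w_t)^2\mid w_{<t}]\big]\ \le\ \norm{g_t}_2^2\norm{y_t}_2^2+\tau . \]
If $\norm{y_t}_2^2\le0.9$ for every $t$, then $\norm{g_1}_2^2\le0.9^{k-1}+10\tau<\beta^2/4$, a contradiction. Hence some $y=y_t$ has $\norm{y}_2^2>0.9$. As $\sgn(y)$ is constant on the parts,
\[ \EE[z\,\sgn(y)]=\EE[\bar z\,\sgn(y)]\ge\EE|y|-\alpha\ge0.9-\alpha\ge0.8 . \]
Thus $z$ and $\sgn(y)$ differ in at most $n/10$ positions. \qed
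\end{proof}

\begin{proof}(of Theorem~\ref{thm:codes})
Take the code of Fact~\ref{fact:tashma} and set $\beta=2^{1-c(\log(1/\eps))^{1/6}}$. For $c$ small in terms of $C_2$, and all small $\eps$, both hypotheses of Theorem~\ref{thm:peel} on $\beta$ and $\tau$ hold. A word $\chi_z$ within relative distance $(1-\beta)/2$ of $g$ satisfies $\EE[g\chi_z]\ge\beta$. So the decoder of $\mathcal C_0$ recovers $z$ from one of the candidates. We decode every candidate, form its direct sum, and keep the words that are close enough to $g$. The radius $(1-\beta)/2$ exceeds half the distance, which is at most $(1+\eps)/4$. \qed
\end{proof}

\section{Maximum Cut}\label{sec:maxcut}
We work with constraints of the form $z(u)=\sigma_ez(v)$, where $u\ne v$ and $\sigma_e=\pm1$, on variables $z\in\{\pm1\}^n$. Trevisan's algorithm~\cite{Trevisan} repeatedly rounds an eigenvector to a partial assignment and removes the assigned variables. Theorem~\ref{thm:power} supplies a good enough vector. It also ensures that each round assigns many variables.

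\begin{theorem}\label{thm:lin}
For all $\delta>0$ and $D\ge1$ there are $C_3,c_3>0$ such that the following holds. Suppose that each of $n$ variables lies in at most $D$ constraints, and that some assignment violates at most $\eps n$ constraints, where $\eps\ge n^{-c_3}$ is given. Then an assignment that violates at most $C_3\sqrt\eps\,n$ constraints can be found in deterministic $\OO(n^{1+\delta})$ time.
\end{theorem}

Theorem~\ref{thm:maxcut} follows from this by the degree reduction of Papadimitriou and Yannakakis~\cite{PY}.

\section*{Appendix}
\section*{Omitted Proofs}

\begin{proof}(of Lemma~\ref{lem:spencer})
Let $y_u$ and $q_u$ be the running sums of $s_ia_i(u)$ and $a_i(u)^2$. Set $\theta=\sqrt{2\ln(2p)}/\sigma$ and
\[ \Phi=\sum_u\cosh(\theta y_u)\,e^{-\theta^2q_u/2}. \]
The average of $\cosh(\theta(y\pm a))$ is $\cosh(\theta y)\cosh(\theta a)\le\cosh(\theta y)e^{\theta^2a^2/2}$. So one of the two signs does not increase $\Phi$, and we find it by examining only the support of $a_i$. At the end $\Phi\le p$. Hence $e^{\theta|y_u|}\le2p\,e^{\theta^2\sigma^2/2}$, which is the claim. \qed
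\end{proof}

\begin{proof}(of Theorem~\ref{thm:balance})
Set $L_i=2^{i+1}h^{2^i-1}$. The list $\mathcal T_i$ has the following properties.
\begin{enumerate}[(i)]
\item It is closed under transposition, and the row and column of each term share their first $i$ digits.
\item Each term has $|I|=2^i$.
\item Each row and each column contains at most $\Delta_i$ terms.
\item Each $e\in E$ occurs in at most $L_i$ terms.
\end{enumerate}
These hold for $i=0$. In the inductive step, (i) and (ii) are immediate from the construction. A term is the first member of at most $D_i$ pairs and the second member of at most $D_i$ pairs. This gives (iii) and (iv), since $\Delta_{i+1}=\Delta_iD_i$ and $L_{i+1}=2L_iD_i$. It also shows that every list has at most $2|E|h^{2^k}\le2|E|n^{\gamma/4}$ terms. The running time follows.

Fix any signs, and let $M_i$ be the symmetric matrix represented by $\mathcal T_i$. For a term $T$, write $u_T$ for its row and $m_T=\pm1$ for its value. By (i), each column has at most $r$ groups. It therefore has at most $\Delta_i/D_i+r\le2\Delta_i/D_i$ bundles, because $\Delta_i/D_i=d/h\ge r$. Cauchy--Schwarz within each column gives
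\[ \norm{M_ix}^2\ \le\ \frac{2\Delta_i}{D_i}\sum_{\text{bundles }b}\ \sum_{T,T'\in b}m_Tm_{T'}\,x_{u_T}x_{u_{T'}} . \]
The pairs with disjoint sets $I,I'$ contribute exactly $x^\top M_{i+1}x$ to the double sum. By (ii) and (iv), each term meets at most $2^iL_i$ terms, itself included. Using $|ab|\le(a^2+b^2)/2$ and (iii), the remaining pairs contribute at most $2^iL_i\Delta_i\norm{x}^2$. So $\rho_i=\norm{M_i}/\Delta_i$ satisfies
\begin{equation}\label{eq:rec}
\rho_i^2\ \le\ 2\rho_{i+1}+4^{i+1}/h .
\end{equation}

By (i), $M_k$ is diagonal. Its entries are $M_k(u,u)=\sum_es_ea_e(u)$, where $a_e$ depends only on signs chosen before $s_e$. We have $|a_e(u)|\le L_k$ and $\sum_e|a_e(u)|\le\Delta_k$, so
\[ \sum_e(a_e(u)/\Delta_k)^2\le L_k/\Delta_k=2^{k+1}/d . \]
The other $|X|$ coordinates have sums of squares at most $1/d$. Apply Lemma~\ref{lem:spencer} with $\sigma^2=2^{k+1}/d$. It bounds both $\rho_k$ and every $|\sum_{e\ni u}s_e|/d$ by $\OO(\sqrt{\ln n/d})\le1/h$. Iterating \eqref{eq:rec} gives $\norm{M(s)}/d=\rho_0=\OO(h^{-2^{-k}})$. Thus $\kappa_0=\gamma4^{-k}/8$ works. \qed
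\end{proof}

\begin{proof}(of Lemma~\ref{lem:round})
(a) Set $\omega=1-n^{-\kappa_0/2}$, $q=\lceil2\log_2n\rceil$ and $p=\lceil\gamma\log_2n\rceil+1$. Start from $\omega A$ and round its entries toward zero to multiples of $2^{-q}$. This changes each entry by at most $n^{-2}$, and the matrix by at most $1/n$ in operator norm.

For $b=q,q-1,\ldots,p+1$, let $E$ be the set of positions holding an odd multiple of $2^{-b}$, and let $\sigma$ record the signs of those entries. As long as the matrix is normalized, each index lies in at most $d=2^b\ge n^\gamma$ pairs of $E$. Apply Theorem~\ref{thm:balance} and add $2^{-b}M(s)$. The absolute value of the entry at $e$ changes by $2^{-b}s_e$, and all entries become multiples of $2^{-b+1}$. Each absolute row sum changes by at most $n^{-\kappa_0}$, and the change in the matrix has norm at most $n^{-\kappa_0}$. Since $qn^{-\kappa_0}\le1-\omega$, the matrix stays normalized throughout. Its support never grows, which gives the running time.

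At the end all entries are multiples of $2^{-p}$, so each row has at most $2^p\le4n^\gamma$ non-zero entries. Each entry has moved from $\omega A$ by at most $n^{-2}+2^{-p}\le n^{-\gamma}$. The distance from $A$ is at most $1/n+2n^{-\kappa_0/2}\le n^{-\kappa}$ for $\kappa=\min\{\kappa_0/4,\gamma^2\}$.

(b) Set $P_0=A$ and $P_{i+1}=\textsc{Round}(P_i^2)$, and output $P_{\log_2\ell}$. For normalized $F$ and $G$, the identity $F^2-G^2=F(F-G)+(F-G)G$ shows that squaring at most doubles their distance. This holds both in operator norm and in the largest absolute entry. So the operator distance from $P_i$ to $A^{2^i}$ is at most $(2^i-1)\eta$. Likewise, the entrywise distance from $P_i$ to $\omega^{2^i-1}A^{2^i}$ is at most $(2^i-1)n^{-\gamma}$. \qed
\end{proof}

\begin{proof}(of Lemma~\ref{lem:search})
The recursion has depth at most $10/\gamma$, a constant. We (\emph{a}) implement the steps, (\emph{b}) analyze the returned vectors, and (\emph{c}) analyze the returned sets.

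(\emph{a}) For Step~\ref{step:split}, halve every current part $\log_2K$ times. To halve a part, pair up its elements. Apply Lemma~\ref{lem:spencer} to the vectors $(|P'_{vu}|-|P'_{vu'}|)_{v\in X}$, one for each pair $(u,u')$. The sign decides which element of the pair goes to which half. In coordinate $v$ the sum of squares is at most $\sum_u(P'_{vu})^2\le\zeta$. So the masses of row $v$ in the two halves differ by at most $\sqrt{2\zeta\ln(2n)}\le1/K$. By induction, a part has mass at most $2^{-i}+1/K$ after $i$ halvings, as required.

The matrix $P'[X,X_j]$ thus has absolute row sums at most $2/K$ and absolute column sums at most $1$. Three things follow: $\norm{B_j}\le1$, the matrix $B_j^\top A^2B_j$ is normalized, and $\sqrt{K/2}\,B_j$ maps $[-1,1]^{X_j}$ into $[-1,1]^X$.

The matrices $B_j^\top A^2B_j$ have $\OO(n^{4\gamma})$ non-zero entries per row, so forming and rounding all of them takes $\widetilde\OO(|X|n^{5\gamma})$ time. The list of sign vectors has $\widetilde\OO(K^{12})$ members, each tested in $\OO(|X|n^\gamma)$ time. The other steps are cheaper. The sets $X$ at one depth are disjoint, so the total time is $\OO(n^{1+6\gamma})$.

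(\emph{b}) Consider Step~\ref{step:local}. By Lemma~\ref{lem:round}(b), for each $u\in Y$, row $u$ of $A^\ell$ has an entry of absolute value at least $\zeta-\ell n^{-\gamma}\ge\zeta/2$. So $(A^{2\ell})_{uu}\ge\zeta^2/4$. As $A^{2\ell}$ is normalized, averaging over the list gives
\[ \EE\norm{A^\ell x}^2=\sum_{u,v\in Y}\EE[x_ux_v](A^{2\ell})_{uv}\ \ge\ \Big(\frac{\zeta^2}4-\frac{\zeta^2}8\Big)|Y|\ \ge\ n^{-\gamma}|Y| . \]
Here $\norm{x}^2=|Y|$. The returned vector $x'=A^{\ell-1}x$ lies in $[-1,1]^X$ and has $\norm{x'}^2\ge\norm{A^\ell x}^2\ge\mu n^{-\gamma}|X|$. By \eqref{eq:ratio},
\[ \norm{Ax'}\ge n^{-\gamma/(2\ell)}\norm{x'}\ge n^{-\kappa/2}\norm{x'} . \]

Now consider Step~\ref{step:lift}, and suppose that $\norm{A_jx}\ge\theta\norm{x}$ with $\theta\ge2\eta$. Then
\[ \norm{AB_jx}\ \ge\ \norm{B_j^\top A^2B_jx}\ \ge\ (\theta/2)\norm{x}\ \ge\ (\theta/2)\norm{B_jx} . \]
So $x'=\sqrt{K/2}\,B_jx\in[-1,1]^X$ satisfies $\norm{Ax'}\ge(\theta/2)\norm{x'}$. Since $\norm{B_jx}\ge\norm{AB_jx}$, it also satisfies
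\[ \frac{\norm{x'}^2}{|X|}\ \ge\ \frac{\theta^2}{8}\cdot\frac{\norm{x}^2}{|X_j|} . \]
At every level $\theta\ge2^{-10/\gamma}n^{-\kappa/2}\ge n^{-2\kappa/3}\ge2\eta$. The density $\norm{x}^2/|X|$ loses a factor $\OO(n^\kappa)$ per level. This is $\OO(n^{10\gamma})$ in total, because $\kappa\le\gamma^2$. This proves outcome (a).

(\emph{c}) When a set is returned, each depth contributes at most $\mu n$ indices to it. We show, from the leaves up, that each call satisfies $\norm{Ax}\le n^{-\Omega(1)}\norm{x}$ for all $x$ vanishing on its returned set. By symmetry, the columns of $P$ outside $Y$ have no entry above $\zeta$ in absolute value. So $Px=P'x$ for such $x$.

In Step~\ref{step:base} we have $\norm{P'}\le K\zeta=K^{-2}$. Hence $\norm{A^\ell x}\le(K^{-2}+\ell\eta)\norm{x}$, and \eqref{eq:ratio} gives the claim.

In Step~\ref{step:union}, let $x_j$ be the restriction of $x$ to $X_j$. By induction $\norm{A_jx_j}\le\rho\norm{x_j}$ with $\rho=n^{-\Omega(1)}$. Therefore
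\[ \norm{AB_jx_j}^2=\ip{x_j}{B_j^\top A^2B_jx_j}\le(\rho+\eta)\norm{x_j}^2 . \]
By Cauchy--Schwarz over the $K$ parts,
\[ \norm{APx}=\sqrt{2/K}\,\Big\|\sum_jAB_jx_j\Big\|\le\sqrt{2(\rho+\eta)}\,\norm{x} . \]
So $\norm{A^{\ell+1}x}\le(\sqrt{2(\rho+\eta)}+\ell\eta)\norm{x}$, and \eqref{eq:ratio} again gives the claim. Both $\ell$ and the depth are constants, so the final exponent $\kappa'$ is a positive constant. We may decrease it to ensure $\kappa'\le\kappa/2$. \qed
\end{proof}

\begin{proof}(of Theorem~\ref{thm:power})
Take $\gamma\le\delta/20$ and $c=\kappa'/2$. Pad $A$ with zeros so that its size $n$ is a power of two; this at most doubles the size. Let $L$ be the largest power of two with $\lambda^L\ge2n^{-\kappa'}$. By the range of $\lambda$, such an $L$ exists and $L\le n^{c}\ln n$. By maximality, $\lambda^L\le n^{-\kappa'/3}$. Compute $Q=\textsc{Power}(\textsc{Round}(A),L)$. Since $c\le\kappa/4$,
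\[ \norm{Q-A^L}\le2L\eta\le\tfrac12n^{-2\kappa/3}\le n^{-\kappa'} . \]
Run $\textsc{Search}(Q,\mu')$ with $\mu'=\mu/(2+20/\gamma)$.

Suppose it returns a set $Y$. Then $\norm{A^Lx}\le2n^{-\kappa'}\norm{x}\le\lambda^L\norm{x}$ for all $x$ vanishing on $Y$. By \eqref{eq:ratio}, this is outcome (b).

Suppose it returns a vector $x$. Then $\norm{A^Lx}\ge n^{-\kappa}\norm{x}\ge\lambda^{CL}\norm{x}$ with $C=3\kappa/\kappa'$. Output $x'=A^{L-1}x$ with the padded coordinates removed. By \eqref{eq:ratio}, $\norm{Ax'}\ge\lambda^C\norm{x'}$. Also
\[ \norm{x'}^2\ge\norm{A^Lx}^2\ge\mu'n^{1-12\gamma-2\kappa}\ge\mu n^{1-\delta}. \]
Computing $x'$ takes $L$ multiplications by $A$, which fits within the time bound. \qed
\end{proof}

\begin{proof}(of Theorem~\ref{thm:cutnorm})
We build vectors $x_1,x_2,\ldots\in[-1,1]^n$. Let $b(u)=\sum_ix_i(u)^2$ and $U=\{u:b(u)<1\}$. While $n-|U|<\eps n/8$, apply Theorem~\ref{thm:power} to $A[U,U]$ with $\lambda=\eps/2$, $\mu=\eps/8$ and exponent $\delta/3$.

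If it returns a set $Y$, then fewer than $\eps n/4$ indices lie outside $U\setminus Y$. Their rows and columns contribute less than $\eps n/2$ to any $\ip{z'}{Az}$, and the remaining block contributes at most $\lambda n$. We report that $\norm{A}_{\infty\to1}<\eps n$. Otherwise we append the returned vector, extended by zero.

We always have $b\le2$, so the loop ends after $p=\OO_\eps(n^{\delta/3})$ rounds. At that point $\sum_i\norm{x_i}^2\ge\eps n/8$. Hence $\sum_i\norm{Ax_i}^2\ge an$, where $a=(\eps/2)^{2C}\eps/8$.

Let $y=\sum_is_ix_i$ with $4$-wise independent signs. Then $\EE\norm{Ay}^2\ge an$ and $\EE y(u)^4\le3b(u)^2\le12$. Let $y'$ be $y$ clipped to $[-R,R]$, where $R=\sqrt{48/a}$. We have $\EE\norm{y-y'}^2\le12n/R^2=an/4$, so $\EE\norm{Ay'}^2\ge an/4$ by the triangle inequality. Trying all $\OO(p^2)$ sign vectors, we find $x=y'/R\in[-1,1]^n$ with $\norm{Ax}^2\ge a^2n/192$.

Set $z'=\sgn(Ax)$ and $z=\sgn(Az')$. The entries of $Ax$ lie in $[-1,1]$, so
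\[ \ip{z'}{Az}\ge\ip{z'}{Ax}\ge\norm{Ax}^2\ge\eps^{C_1}n \]
for a suitable $C_1$ that depends only on $C$. \qed
\end{proof}

\begin{proof}(of Lemma~\ref{lem:regularity})
We first derive a subroutine. Let $G$ be a $[-1,1]$-valued function of $w_{\le t}$. Define the symmetric matrix $A$ by $\ip{x'}{Ax}=n\EE[(B_Gx')(B_Gx)]$. Its absolute row sums are at most $n\Pr[w_t=u]=1$, so it is normalized. Each prefix lies in at most $|W|/n$ tuples, so $\nnz{A}=\OO(n)$. Apply Theorem~\ref{thm:cutnorm} with $\eps=\alpha^4$. There are two outcomes.
\begin{itemize}
\item We learn that $\norm{B_Gx}_1\le\norm{B_Gx}_2\le\alpha^2$ for all $x\in[-1,1]^n$.
\item We obtain $f,f'\in\{\pm1\}^n$ with $\EE[(B_Gf')(B_Gf)]\ge\nu$. As $|B_Gf'|\le1$, the function $a=\sgn(B_Gf)$ then satisfies $\EE[G\,a(w_{<t})f(w_t)]\ge\nu$.
\end{itemize}

Let $\psi$ be the function with $\psi(0)=0$ whose derivative $\psi'(\xi)$ is $\xi$ clipped to $[-1/\alpha,1/\alpha]$. It satisfies
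\[ 0\le\psi(\xi)\le\xi^2/2,\qquad\psi(\xi-\xi')\le\psi(\xi)-\xi'\psi'(\xi)+\xi'^2/2,\qquad|\xi-\psi'(\xi)|\le\alpha\,\psi(\xi). \]
Start with $H=0$ and run the subroutine on $G=\alpha\,\psi'(g-H)$. Whenever it returns $a$ and $f$, add $\nu\,a(w_{<t})f(w_t)$ to $H$ and repeat. The potential $\EE\psi(g-H)$ starts at no more than $1/2$, and each step lowers it by at least $\nu^2/2$. So we stop with $H=\nu\sum_{j\le J}a_jf_j$ and $J\le\nu^{-2}$.

At that point, for all $x\in[-1,1]^n$,
\[ \norm{B_{g-H}x}_1\ \le\ \norm{B_Gx}_1/\alpha+\alpha\EE\psi(g-H)\ \le\ 2\alpha . \]
By \eqref{eq:split}, $B_Hx$ is within $J\nu\tau\le\tau/\nu\le\alpha$ of $\nu\sum_j\EE[f_jx]\,a_j$ in $\norm{\cdot}_1$. Let $\mathcal P$ be the partition generated by $f_1,\ldots,f_J$. The last sum is the same for $x$ and $\bar x$. Both $B_gx$ and $B_g\bar x$ are within $3\alpha$ of it, which proves the lemma. \qed
\end{proof}

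\begin{proof}(of Theorem~\ref{thm:lin})
Take $C$ and $c$ from Theorem~\ref{thm:power} with exponent $\delta'=\min\{\delta,1\}/3$, and set $c_3=c/2$. Let $U$ be the set of unassigned variables, initially $[n]$. While $|U|>100\sqrt\eps\,n$, perform the following round.

Put $\eps_U=\eps n/|U|$, so that $\eps_U\le1/100$. Define
\[ x^\top\Lambda x=\sum_{e=(u,v)\text{ inside }U}(x_u-\sigma_ex_v)^2,\qquad A=I-\Lambda/(2D). \]
The matrix $A$ is normalized and $0\preceq A\preceq I$. Apply Theorem~\ref{thm:power} to $A$ with $\lambda=1-10\eps_U$ and $\mu=\eps_U$. This is allowed because $|U|\ge\sqrt n$ and $\eps_U\ge n^{-c/2}$.

Outcome (b) is impossible. To see this, let $x$ be the promised assignment on $U$, set to zero on $Y$. Then $x^\top\Lambda x\le4\eps n+D|Y|\le(4+D)\eps_U|U|$ and $\norm{x}^2\ge0.99|U|$. So $x^\top Ax\ge(1-3\eps_U)\norm{x}^2>\lambda\norm{x}^2$.

We therefore obtain $x\in[-1,1]^U$ with $\norm{x}^2\ge\eps n^{1-\delta'}$ and $x^\top Ax\ge\norm{Ax}^2\ge(1-20C\eps_U)\norm{x}^2$. Thus $x^\top\Lambda x=\OO(\eps_U)\norm{x}^2$.

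For $\theta$ uniform in $[0,1]$, let $S=\{u:x_u^2>\theta\}$. Let $y$ equal $\sgn(x)$ on $S$ and zero elsewhere. Then $\EE|S|=\norm{x}^2$. Checking the cases of equal and opposite signs gives
\[ \EE|y_u-\sigma_ey_v|\le|x_u-\sigma_ex_v|\,(|x_u|+|x_v|) . \]
By Cauchy--Schwarz, the cost $\sum_{e\text{ inside }U}|y_u-\sigma_ey_v|$ has expectation $\OO(\sqrt{\eps_U})\norm{x}^2$. Thresholds with $|S|<\norm{x}^2/2$ account for at most half of $\EE|S|$. So some threshold has $|S|\ge\norm{x}^2/2$ and cost $\OO(\sqrt{\eps_U})|S|$, and we find it by sorting. Assign the variables of $S$ according to $y$ and remove them from $U$. The cost bounds the number of constraints that are violated inside $S$ or that join $S$ to $U\setminus S$.

When the loop ends, assign the remaining variables arbitrarily. The number of violated constraints is at most
\[ 100D\sqrt\eps\,n+\OO(1)\int_0^n\sqrt{\eps n/t}\,dt=\OO(\sqrt\eps\,n). \]
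There are at most $2n^{\delta'}/\eps\le2n^{3\delta'/2}$ rounds, each taking $\OO(n^{1+\delta'})$ time. \qed
\end{proof}

\begin{proof}(of Theorem~\ref{thm:maxcut})
Assume that $\delta\le1$ and scale the weights to sum to one. Replace each edge $e$ by $\lfloor w_em^{1+\delta/4}\rfloor$ parallel unit edges. This changes the fraction of weight in every cut by $\OO(m^{-\delta/4})$.

Create a variable for each endpoint of each unit edge, and require the two variables of an edge to differ. Join the variables that belong to one vertex by equality constraints, along a bounded-degree multigraph of edge expansion at least one. Such graphs can be built for every size in linear time; see, e.g.,~\cite{CGLNPS}. There are $n=\Theta(m^{1+\delta/4})$ variables.

A cut gives an assignment that violates only the constraints of its uncut unit edges. Conversely, switching the variables of a vertex to their majority value repairs at least as many constraints as it breaks. So an assignment gives a cut with no more uncut unit edges than it has violated constraints.

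Run the algorithm of Theorem~\ref{thm:lin}, with exponent $\delta/2$, for every power of two in $[n^{-c_3},1]$ as the value of its parameter. Abandon any run in which outcome (b) occurs. Output the best of the resulting cuts and the greedy cut. The first guarantee follows.

For the second, choose a constant $\eps_1>0$ with $C\sqrt{2\eps_1}\le1/4$, and let $m$ be large. If the maximum cut has at least a $1-\eps_1$ fraction of the weight, we obtain a $3/4$ fraction. Otherwise the greedy cut, which has at least half of the weight, achieves the ratio $1/(2-2\eps_1)$. Decreasing $c$ if necessary completes the proof. \qed
\end{proof}

\end{document}
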